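\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ab}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Theta functions of curves in polynomial time]{Computation of theta and Kleinian functions of algebraic curves in time polynomial in the genus}
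\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Riemann theta function of an algebraic curve can be evaluated in deterministic polynomial time, the genus being part of the input. If the curve and its homology basis are described by $L$ bits, then $N$ bits of $\theta(z,\tau)$ cost $(L+N)^{O(1)}$ bit operations. Up to a factor independent of $z$, they cost only $N(L+\log N)^{O(1)}$. The second bound also holds for the Kleinian functions $\sigma$, $\zeta_j$, $\wp_{jk}$ of hyperelliptic curves of every genus. For arbitrary Riemann matrices the same problem is NP-hard.
\end{abstract}
\maketitle

\section{Introduction}

This work concerns the numerical evaluation of the special functions attached to an algebraic curve. In genus $1$ they are computed by the methods of Landen and Gauss (see~\cite{CT}). In genus $2$ Smirnov~\cite{Smirnov} computes the Kleinian functions of any complex curve by a quadratically convergent chain of Richelot isogenies. These methods start from the equation of the curve and never sum a theta series. The construction behind them has no analogue for general curves of genus $g\ge4$~\cite{DL}.

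In higher genus one normally computes the Riemann matrix $\tau$ and then discards the curve. Summation of the theta series~\cite{DHBHS} takes a number of terms exponential in $g$. The best general bound is due to Elkies and Kieffer~\cite{EK}, who obtain $N$ bits at a reduced argument in time $2^{O(g\log^2g)}\mathsf M(N)\log N$, where $\mathsf M(N)$ is the cost of multiplication. Barvinok~\cite{Barvinok} gives a randomized approximation scheme for purely imaginary $\tau$ under restrictions on the eigenvalues. Tensor methods~\cite{CW} and Riemann--Hilbert methods~\cite{BNT} reach large genus in experiments on special classes of inputs. A polynomial algorithm for all $\tau$ would imply $\mathrm P=\mathrm{NP}$ (Proposition~\ref{propHard}). So the question is whether the knowledge of the curve removes the exponential dependence on the genus.

We prove that it does. Let an arbitrary plane curve over a number field, with arbitrary singularities, be given together with a symplectic homology basis by $L$ bits. Then $\theta(z,\tau)$ can be computed to $N$ bits at any point $z$ in $(L+N)^{O(1)}$ bit operations (Theorem~\ref{thConstant}). Up to a constant factor, $N(L+\log N)^{O(1)}$ operations suffice (Theorem~\ref{thFast}). The constant cancels in theta quotients and logarithmic derivatives. For Kleinian hyperelliptic functions it is fixed by their normalization, so the problem treated in~\cite{Smirnov} for $g=2$ has, in every genus, a solution that is quasi-linear in $N$ and polynomial in $g$ (Corollary~\ref{corKlein}). As far as we know, no bound polynomial in the genus was available for these problems, even for hyperelliptic curves.

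The idea is to replace the theta series by Fay's determinant identity~\cite{Fay}, which expresses $\theta$ at a sum of $n$ abelian integrals through an $n\times n$ determinant. Determinants were used algorithmically by Couveignes and Ezome~\cite{CE}, who evaluate algebraic functions on Jacobians over finite fields, at points given by divisors, in time polynomial in $g$. Over $\CC$ three more things are needed. First, $z$ must be written as a sum of integrals. Couveignes~\cite{Couv}, \cite[Ch.~12]{EC} solved this inversion problem in polynomial time for modular curves. We use a different and explicit solution, in the spirit of Chebyshev's quadratures with equal weights, and refine it by the bit-burst technique~\cite{ChCh,vdH}. Second, the transcendental factors of the identity must be bounded uniformly in the curve. Third, the identity is homogeneous and does not see the constant factor. We find the constant by integrating the heat equation along a deformation to a rational curve. Variation of the curve is also the classical way to prove Thomae's formula.

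The paper is organized as follows. Section~\ref{secPrelim} fixes the notation and the model of computation. In Section~\ref{secDet} we put Fay's identity into a computable form and estimate its terms. Sections~\ref{secFast} and~\ref{secConst} contain the two main theorems. In Section~\ref{secAlgo} we summarize the algorithm and apply it to Kleinian functions.

\section{Preliminaries}\label{secPrelim}

\subsection{Theta functions and the prime form}
Let $X$ be a compact Riemann surface of genus $g\ge1$ with a symplectic basis $a_j,b_j$ of $H_1(X,\ZZ)$. Let $v$ be the column of holomorphic differentials with $\oint_{a_k}v_j=\delta_{jk}$, let $\tau$ be its matrix of $b$-periods, $Y=\im\tau$, and let $\Ab$ be a primitive of $v$. We put $\|\omega\|^2=\frac i2\int_X\omega\wedge\bar\omega$, so that $\|\xi^Tv\|^2=\xi^TY\xi$ for real $\xi$. Define
\[
\theta(z)=\theta(z,\tau)=\sum_{n\in\ZZ^g}e^{\pi in^T\tau n+2\pi in^Tz},\qquad
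\tilde\theta(z)=e^{-\pi(\im z)^TY^{-1}\im z}\,\theta(z).
\]
Translation by a period multiplies $\tilde\theta$ by an explicit factor of modulus one. As in~\cite{EK}, it is $\tilde\theta$ that we compute with a given absolute error.

We recall some facts from~\cite[Ch.~II]{Fay}. Given a nonconstant meromorphic function $x$, we identify differentials and half-differentials with functions by means of $dx$ and a branch of $\sqrt{dx}$. We always write $p=x(P)$, $q=x(Q)$. The prime form $E(P,Q)$ is antisymmetric, vanishes only for $P=Q$, and equals $(p-q)(1+O((p-q)^2))$ near the diagonal. When $P$ goes around $a_j$ or $b_j$, it is multiplied, up to sign, by $1$ or by $\exp(-\pi i\tau_{jj}-2\pi i(\Ab(P)-\Ab(Q))_j)$. The bidifferential $B=d_Pd_Q\log E$ is symmetric, has zero $a$-periods, and its only pole is $(p-q)^{-2}$ on the diagonal. For $\theta(e)\neq0$ put
\[
S(P,Q)=\frac{\theta(e+\Ab(P)-\Ab(Q))}{\theta(e)E(P,Q)}.
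\]
Fay's identity~\cite[Corollary~2.19]{Fay} states that for $z=\sum_{j=1}^n(\Ab(P_j)-\Ab(Q_j))$
\begin{equation}\label{eqFay}
\frac{\theta(e+z)}{\theta(e)}=\det\big(S(P_j,Q_k)\big)\prod_jE(P_j,Q_j)\prod_{j<k}\frac{E(P_j,Q_k)E(Q_j,P_k)}{E(P_j,P_k)E(Q_j,Q_k)}.
\end{equation}

\subsection{Marked curves and complexity}
Let $\KK\subset\CC$ be a number field, let $F\in\KK[x,y]$ be absolutely irreducible with $d=\deg_yF\geq 1$, and let $X$ be the compact Riemann surface of $F=0$. The zeros of the discriminant and of the leading coefficient of $F$ with respect to $y$ are called \emph{critical values}.

\begin{definition}
A \emph{marking} is a symplectic basis of $H_1(X,\ZZ)$ in which each cycle is given as a list, with repetitions, of closed lifts of polygons in the $x$-plane. The polygons have vertices in $\QQ(i)$ and avoid the critical values. The \emph{size} $L$ of a marked curve is the number of bits in the description of $\KK$ (a minimal polynomial and an isolating disc), of the dense list of coefficients of $F$, and of the marking.
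\end{definition}

The precision is denoted by $N\ge2$. The letter $\Lambda$ stands for a quantity bounded by $(L+\log N)^{O(1)}$ with absolute constants, not the same at each occurrence. In statements that do not involve $N$ it means $L^{O(1)}$. A computation is \emph{fast} if it takes $N\Lambda$ bit operations. The size of any exact object is its bit size.

We use the following standard facts. Arithmetic, $\exp$, $\log$ and Newton refinement of a simple root are fast at precision $N\Lambda$~\cite{BZ}. Factorization and linear algebra over number fields, approximation of roots, and elimination of quantifiers from formulas in a bounded number of variables take polynomial time~\cite{Lenstra,BPR}. A nonzero algebraic number whose degree and logarithmic height are at most $\Lambda$ has modulus between $2^{-\Lambda}$ and $2^\Lambda$ (Liouville's inequality). Finally, the first $\Lambda$ terms of the Puiseux expansions of $y$ at an algebraic point of size $\Lambda$, or at infinity, can be computed in time $\Lambda$~\cite{Chistov} (see also~\cite{Walsh}).

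Hence, for a $\KK$-rational divisor $D$ of size $\Lambda$ with multiplicities at most $\Lambda$, bases of the Riemann--Roch space $\LL(D)$ and of the differentials with divisor $\ge-D$ are computable in time $\Lambda$. Indeed, their elements have the form $\sum_{l<d}c_l(x)y^l/c(x)$ with an explicit denominator $c$ and $\deg c_l\le\Lambda$. The conditions on the poles are linear equations for the coefficients of the $c_l$, which are read off from the expansions.

\subsection{Admissible segments}
Let $Z\subset\CC$ be the zero set of a polynomial of size $\Lambda$. An oriented segment $[q,p]$ is \emph{admissible} for $Z$ if the disc $|x-q|<32|p-q|$ does not meet $Z$. If $Z$ contains the critical values, a lift $c$ of this segment to $X$ lies in a lift of the disc, which we call the disc of $c$.

\begin{lemma}\label{lemBasic}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
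\item A segment of size $\Lambda$ that avoids $Z$ can be cut into $\Lambda$ admissible segments of size $\Lambda$. The same holds with $100$ in place of $32$.
\item A marking of polynomial size can be computed from $F$ in polynomial time.
\item For a marked curve, the entries of $\tau$ and $Y^{-1}$ are bounded by $\Lambda$. If $c$ is a lifted segment admissible for the critical values, then $|\int_cv|\le\Lambda$. If $|z|\le\Lambda$, then $|\theta(z)|\le2^\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The distance from the segment to $Z$ is at least $2^{-\Lambda}$. Bisect every piece that is not admissible. There are $\Lambda$ levels, and on each level a point of $Z$ affects only $O(1)$ pieces.

(ii) Take a rectangular grid with $\Lambda$ lines that surrounds the critical values and has at most one of them in each cell. Its preimage is a cell decomposition of $X$, which is found by continuing $y$ along admissible segments. A canonical system of loops on such a surface is computed in polynomial time~\cite{LPVV}.

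(iii) The mean value inequality in the disc of $c$ gives $|\int_c\omega|\le\|\omega\|$ for holomorphic $\omega$. By~(i) the periods $\xi$ and $\tau\xi$ of $\xi^Tv$ therefore satisfy $|\xi|^2+|\tau\xi|^2\le\Lambda\,\xi^TY\xi$ for real $\xi$. This bounds $Y^{-1}$. Since $|Y\xi|\le|\tau\xi|$, it also bounds $Y$, and then $\tau$ and $\int_cv$. Termwise estimation gives $|\tilde\theta|\le\Lambda^g$.
\end{proof}

By Cauchy's inequalities, $\theta$ has Lipschitz constant $2^\Lambda$ on $|z|\le\Lambda$. Also, a cycle made of $\Lambda$ admissible segments has coordinates at most $\Lambda$ in the marking. They are found by rounding from its periods.

\section{A determinant formula for the theta function}\label{secDet}

Fix a marked curve and let $H$ be the polar divisor of $x$. Choose points $R\ne R_0$ over noncritical integers of modulus at most $\Lambda$, with $R$ not a Weierstrass point. This is possible since there are at most $g^3-g$ Weierstrass points. Adjoin $i$ and the coordinates of $R,R_0$ to $\KK$, and put $x_R=x-x(R)$ and $D=gR-R_0$. Then $\LL(D)=0$, so $\dim\LL(D+H)=d$. In time $\Lambda$ we compute:
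\begin{itemize}
\item holomorphic differentials $u_j=(x_R^{j-1}+O(x_R^g))\,dx$ at $R$, for $1\le j\le g$;
\item differentials $r_j$ with a single pole, at $R$, with principal part $jx_R^{-j-1}dx$;
\item a basis $f_1,\dots,f_d$ of $\LL(D+H)$.
\end{itemize}
If an element of $\LL(D+H)$ vanishes on a general fibre $x=x_0$, then its quotient by $x-x_0$ lies in $\LL(D)=0$. So the $f_l$ form a basis of $\KK(X)$ over $\KK(x)$. Let $f_l^*$ be the dual basis for the trace form. For $P,Q$ in the same general fibre we have
\begin{equation}\label{eqDual}
\sum_lf_l(P)f_l^*(Q)=\begin{cases}1,&P=Q,\\0,&P\neq Q.\end{cases}
\end{equation}
We define
\[
K(P,Q)=\frac{\sum_lf_l(P)f_l^*(Q)}{p-q},\qquad K^0(P,Q)=K(P,Q)-\frac1{p-q},\qquad \kappa=\sum_lf_l^*\frac{df_l}{dx}.
\]
The function $K$ is the classical kernel of Weierstrass (see~\cite{Baker}). Its relation to $S$ given below also underlies~\cite{Korotkin}.

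Fix $\Delta\in\KK[x]$ of size $\Lambda$ that vanishes at the critical values and at $x(R),x(R_0)$, and such that $u_j,r_j,f_l,f_l^*,\kappa$ and $d(y^l)/dx$, $l<d$, all have the form
\begin{equation}\label{eqForm}
\Delta(x)^{-1}\sum_{l<d}c_l(x)y^l,\qquad c_l\in\KK[x].
\end{equation}
In this section and the next, admissibility refers to the zeros of $\Delta$. We move the polygons of the marking slightly off these zeros and cut them by Lemma~\ref{lemBasic}(i), with the constant $100$. The lifted pieces are called \emph{edges}. Put
\[
A=\Big(\oint_{a_k}u_j\Big)_{jk},\qquad \rho_j=r_j-\sum_k\Big(\oint_{a_k}r_j\Big)v_k,\qquad \mu=-\kappa\,dx+\sum_k\Big(\oint_{a_k}\kappa\,dx\Big)v_k .
\]
Thus $u=Av$, and $\rho_j,\mu$ have zero $a$-periods.

Let $c_1,\dots,c_n$ be lifted admissible segments, where $c_j$ goes from $Q_j$ to $P_j$, and let the $2n$ numbers $p_j,q_j$ be distinct. We set $M_{jk}=(p_j-q_j)K(P_j,Q_k)$ and
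\begin{align*}
\EE_j&=\exp\Big(\int_{c_j}\mu+\frac12\int_{c_j}\big(K^0(P_j,\cdot)-K^0(Q_j,\cdot)\big)dx-\frac12\sum_l\int_{c_j}\rho_l\int_{c_j}u_l\Big),\\
\EE_{jk}&=\exp\Big(\int_{c_k}\big(K(P_j,\cdot)-K(Q_j,\cdot)\big)dx-\sum_l\int_{c_j}\rho_l\int_{c_k}u_l\Big).
\end{align*}
If $c_k$ passes through $P_j$ or $Q_j$, it is slightly deformed. The residues are integers, so the deformation does not affect $\EE_{jk}$.

\begin{theorem}\label{thDet}
There exist $e\in\CC^g$ and $m\in\{0,1\}^g$, independent of the segments, with $|e|\le\Lambda$ and $\theta(e)\ne0$, such that the function $\Phi(z)=e^{\pi im^Tz}\theta(e+z)/\theta(e)$ satisfies
\begin{equation}\label{eqMain}
\Phi\Big(\sum_j\int_{c_j}v\Big)=\det M\,\prod_j\EE_j\prod_{j<k}\EE_{jk}.
\end{equation}
Moreover, $\big|\log|\EE_j|\big|\le\Lambda$. If $p_j,q_j,p_k,q_k$ have modulus at most $2^\Lambda$, and $p_j,q_j$ are at distance at least $2^{-\Lambda}$ from $p_k,q_k$, then also $\big|\log|\EE_{jk}|\big|\le\Lambda$.
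\end{theorem}

We need two lemmas. Since $gR$ is nonspecial, Riemann's theorem gives $e\in\CC^g$, unique modulo periods, such that $\theta(e+\Ab(P)-\Ab(R_0))$ has divisor $gR$ as a function of $P$. Taking $P=R_0$ shows $\theta(e)\neq0$. Let $h(P)=S(P,R_0)$. Then $h^2dx$ is a multivalued differential with divisor $2D$. Its multipliers are $1$ along $a_j$ and $e^{-4\pi ie_j}$ along $b_j$.

\begin{lemma}\label{lemKernel}
The representative $e$ can be chosen so that $\re e\in[0,1)^g$ and, for some $m\in\{0,1\}^g$,
\begin{gather}
K(P,Q)=S(P,Q)\frac{h(Q)}{h(P)},\qquad d\log h=\mu-\pi i\,m^Tv,\label{eqKS}\\
B(P,Q)=-\partial_pK(P,Q)+\sum_l\rho_l(P)u_l(Q).\label{eqB}
\end{gather}
\end{lemma}
\begin{proof}
Fix a general $Q$. By~\eqref{eqDual}, $K(\cdot,Q)$ belongs to $\LL(D+Q)$ and has principal part $1/(p-q)$ at $Q$. The same is true of $S(\cdot,Q)h(Q)/h(\cdot)$, because the multipliers cancel. Their difference lies in $\LL(D)=0$.

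Comparing the constant terms on the diagonal gives $\kappa\,dx=(\nabla\log\theta(e))^Tv-d\log h$. Hence $d\log h=\mu+\lambda^Tv$, where the vector $\lambda$ of $a$-periods of $d\log h$ lies in $\pi i\ZZ^g$. Replacing $e$ by $e+\tau n$ replaces $\lambda$ by $\lambda-2\pi in$, and translations of $e$ by $\ZZ^g$ change nothing. This proves~\eqref{eqKS}.

By~\eqref{eqKS}, the differential $K(P,\cdot)\,dx$ vanishes to order $g$ at $R$. Its only poles are simple, at $P$ and $R_0$, with residues $-1$ and $1$. So $B+\partial_pK$ is a holomorphic differential in $Q$, and its first $g$ Taylor coefficients at $R$ are those of $B(P,\cdot)$. The coefficient of $x_R^{l-1}$ in $B(P,\cdot)$ is a differential in $P$ with zero $a$-periods and with the same pole as $r_l$. It therefore equals $\rho_l(P)$, which proves~\eqref{eqB}.
\end{proof}

\begin{lemma}\label{lemGreen}
Let $U\subset X$ be mapped isomorphically onto $|x-q|<32\varrho$, and let $P,Q\in U$ with $0<|p-q|\le2\varrho$. Put $\ell=\log|(x-p)/(x-q)|$ and $U'=U\cap\{|x-q|<4\varrho\}$. Let $G$ be harmonic on $X\setminus\{P,Q\}$, with $G-\ell$ harmonic in $U$. Then, after adding a constant to $G$, both $|G|$ on $X\setminus U'$ and $|G-\ell|$ on $U'$ are bounded by an absolute constant.
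\end{lemma}
\begin{proof}
Let $s$ be the oscillation of $G$ on $\partial U'$. By the maximum principle it equals the oscillation on $X\setminus U'$. We have $|\ell|\le\log2$ on $U\setminus U'$. So the oscillation of $G-\ell$ on the concentric disc of radius $16\varrho$ is at most $s+2\log2$. By Harnack's inequality, its oscillation on $U'$ is at most $\frac{16}{25}(s+2\log2)$. Thus $s\le\frac{16}{25}(s+2\log2)+2\log2$, and $s$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thDet}]
By~\eqref{eqKS}, with $z=\sum\int_{c_j}v$,
\[
\det(S(P_j,Q_k))=\det(K(P_j,Q_k))\exp\Big(\sum_j\int_{c_j}\mu-\pi im^Tz\Big).
\]
The quotient of prime forms in~\eqref{eqFay} equals $\exp(-\int_{c_j}\int_{c_k}B)$, which is $\EE_{jk}$ by~\eqref{eqB}. In the disc of $c_j$, the function $\log(E(P,Q)/(p-q))$ is holomorphic, symmetric, and zero on the diagonal. Its mixed derivative is $B-(p-q)^{-2}$. Therefore
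\[
\frac{E(P_j,Q_j)}{p_j-q_j}=\exp\Big(-\frac12\int_{c_j}\int_{c_j}\big(B-(p-q)^{-2}\big)\Big)=\EE_j\exp\Big(-\int_{c_j}\mu\Big).
\]
Substitution in~\eqref{eqFay} gives~\eqref{eqMain}.

Next we bound $\int_c\mu$ for an admissible $c$ that starts at $Q$ and has length $\varrho$. The poles $Z_\nu$ of $\mu$ are simple and lie outside the disc of $c$. The residues $n_\nu$ are the coefficients of $D-\frac12\operatorname{div}(dx)$, so $\sum|n_\nu|\le\Lambda$. Add a holomorphic differential to $\mu$ to obtain $\mu^\sharp$ with purely imaginary periods. For $P$ and $G$ as in Lemma~\ref{lemGreen}, Green's formula gives
\[
\Big|\re\int_Q^P\mu^\sharp\Big|=\Big|\sum_\nu n_\nu G(Z_\nu)\Big|\le\Lambda .
\]
By the Borel--Carath\'eodory inequality $|\int_c\mu^\sharp|\le\Lambda$. This applies to the edges, and $\mu=\mu^\sharp-\sum_k(\oint_{a_k}\mu^\sharp)v_k$. Hence $|\int_c\mu|\le\Lambda$. Since $\oint_{b_j}d\log h\equiv-2\pi ie_j$ modulo $\pi i\ZZ$, it follows from~\eqref{eqKS} that $|e|\le\Lambda$.

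Finally, put $y_j=\im\int_{c_j}v$, so $|y_j|\le\Lambda$. The function
\[
G_j(Z)=\log\Big|\frac{E(P_j,Z)}{E(Q_j,Z)}\Big|+2\pi y_j^TY^{-1}\im\Ab(Z)
\]
is single-valued, and Lemma~\ref{lemGreen} applies to it. If $\ell_j$ is the corresponding logarithm, then
\begin{align*}
\log|\EE_{jk}|&=G_j(Q_k)-G_j(P_k)+2\pi y_j^TY^{-1}y_k,\\
2\log\Big|\frac{E(P_j,Q_j)}{p_j-q_j}\Big|&=(G_j-\ell_j)(Q_j)-(G_j-\ell_j)(P_j)+2\pi y_j^TY^{-1}y_j .
\end{align*}
The required bounds follow.
\end{proof}

\section{Evaluation up to a constant factor}\label{secFast}

We begin with the first main result. Here $e$ is the point from Theorem~\ref{thDet}. It does not depend on $N$ or $z$.

\begin{theorem}\label{thFast}
For a marked curve of size $L$ we have $\big|\log|\theta(e)|\big|\le L^{O(1)}$. There is a deterministic algorithm that, given the curve, $N\geq2$, and $z\in\QQ(i)^g$ with coordinates of size at most $N$, computes $\tau$, $e$ modulo $\ZZ^g$, and $\tilde\theta(z,\tau)/\theta(e,\tau)$ with error at most $2^{-N}$ in $N(L+\log N)^{O(1)}$ bit operations.
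\end{theorem}

The proof rests on two lemmas. The first is the binary splitting method of~\cite{ChCh,vdH}, with the dependence on the curve taken into account.

\begin{lemma}\label{lemIntegrals}
Let $\varphi$ be a function of the form~\eqref{eqForm} of size $\Lambda$, and let $c$ be a lifted admissible segment $[q,p]$. Assume that $|q|\le2^\Lambda$ and that $q$ is at distance at least $2^{-\Lambda}$ from the zeros of $\Delta$. Let $\xi$ satisfy either $\xi\in\{p,q\}$ or $2^{-\Lambda}\le|\xi-q|\le2^\Lambda$. Assume that for some $1\le\beta\le N\Lambda$
\begin{equation}\label{eqBalanced}
p,q,\xi\in\QQ(i)\text{ have size at most }\Lambda\beta,\qquad|p-q|\le2^{\Lambda-\beta}.
\end{equation}
Then the values of $\varphi$ at the ends of $c$, the integral $\int_c\varphi\,dx$, and the integral
\[
\int_c\frac{\varphi\,dx}{\xi-x}\quad\text{if }|\xi-q|\ge3|p-q|,\qquad
\int_c\frac{\varphi(x)-\varphi(\xi)}{\xi-x}\,dx\quad\text{if }|\xi-q|<3|p-q|
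\]
can be computed fast to $N\Lambda$ bits. In the last case $\varphi(\xi)$ is taken in the disc of $c$.
\end{lemma}
\begin{proof}
Expand the function at $x_0=q$, or at $x_0=\xi$ for the last integral. Each quantity is obtained from sums $\sum\varphi_nw^n$, $\sum\varphi_nw^n/n$ or $\sum\varphi_nw^n/(n+1)$. Here $\varphi_n$ are the Taylor coefficients of $\varphi$ or of $\varphi/(\xi-x)$, and $w$ is $p-x_0$ or $q-x_0$. The expanded function is bounded by $2^\Lambda$ on a disc of radius $\varrho\ge\max(2|w|,2^{-\Lambda})$ around $x_0$. So $|w|/\varrho\le\min(\frac12,2^{\Lambda-\beta})\le2^{-\beta/\Lambda}$, and $N\Lambda/\beta$ terms suffice.

The vector $W=(y^l/\Delta)_{l<d}$ satisfies a system $\Delta W'=CW$ with a polynomial matrix $C$ of size $\Lambda$. The vector $W/(\xi-x)$ satisfies a similar system with leading coefficient $(\xi-x)\Delta$. In each case the leading coefficient does not vanish at $x_0$. Hence the Taylor coefficients obey a linear recurrence of order $\Lambda$ whose coefficients have size $\Lambda\beta$. A partial sum is thus obtained by applying to $W(x_0)$ a product of $N\Lambda/\beta$ matrices over $\KK$, of dimension $\Lambda$ and with entries of size $\Lambda\beta$. Represent these as integer matrices with a scalar denominator and multiply them along a balanced tree. On each level of the tree the total size is $N\Lambda$, so this is fast.

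It remains to find $y(x_0)$ to $N\Lambda$ bits. The roots of $F(x_0,\cdot)$ are bounded by $2^\Lambda$ and separated by $2^{-\Lambda}$, so Newton's method applies. The correct root at $\xi$ is identified by the series at $q$, summed to $\Lambda$ bits.
\end{proof}

In particular, $A$ and the other periods can be computed fast. The entries of $A^{-1}$ are Taylor coefficients of $v$ at $R$, so they are bounded by $2^\Lambda$ by Lemma~\ref{lemBasic}(iii). Hence $\tau$ and the integrals of $v,\rho_j,\mu$ can also be computed fast.

\begin{lemma}\label{lemInversion}
Given $z$ with $|z|\le\Lambda$, known to $N\Lambda$ bits, one can compute fast lifted admissible segments $c_1,\dots,c_n$, $n\le\Lambda$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|z-\sum_j\int_{c_j}v|\le2^{-N}$.
\item Every $p_j,q_j$ has modulus at most $2^\Lambda$ and is at distance at least $2^{-\Lambda}$ from the zeros of $\Delta$ and from $p_k,q_k$, $k\ne j$.
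\item For $j\le k$, condition~\eqref{eqBalanced} holds for the segment $c_k$ and $\xi\in\{p_j,q_j\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first prepare the points at which small corrections will be made. Let $J=\lceil2\log_2N\rceil$. For $0\le\nu<J$ and $1\le l\le g$, let $Q_{\nu l}$ be the point near $R$ with $x_R=(\nu g+l)\eta$. Here $\eta=2^{-\Lambda}$ is so small that $100Jg\eta$ is less than the distance from $x(R)$ to the edges and to the other zeros of $\Delta$. The matrix $(u_j(Q_{\nu l}))_{jl}$ differs by at most $2^\Lambda\eta^g$ from a Vandermonde matrix whose inverse has norm at most $2^\Lambda\eta^{1-g}$. In these two bounds $\Lambda$ does not depend on $\eta$. So, for a suitable $\eta=2^{-\Lambda}$, the matrices $V_\nu=(v_j(Q_{\nu l}))_{jl}$ satisfy $|V_\nu^{-1}|\le2^\Lambda$.

Taylor's formula now gives an integer $\Lambda_1\le\Lambda$ with the following property. Let $|w|\le2^{-\beta}$ with $\beta\ge2\Lambda_1$, and let $\delta$ be $V_\nu^{-1}w$ rounded to a dyadic vector with accuracy $2^{-2\beta}$. Let $c_{\nu l}$ be the segment that starts at $Q_{\nu l}$ with increment $\delta_l$. Then
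\begin{equation}\label{eqCorrection}
|\delta|\le2^{\Lambda_1-\beta}\le\frac{\eta}{100},\qquad\Big|w-\sum_l\int_{c_{\nu l}}v\Big|\le2^{\Lambda_1-2\beta}\le2^{-3\beta/2}.
\end{equation}
Put $\beta_0=2\Lambda_1$.

Now we approximate $z$ to $\beta_0$ bits. By Lemma~\ref{lemBasic}(iii), $z$ is a real combination of the periods with coefficients at most $\Lambda$. Repeating and reversing edges, we write $z=\sum_cs_c\int_cv$ with $\Lambda$ terms and $0\le s_c\le1$, and we round the $s_c$ to $\Lambda$ bits. Consider one term, with $c$ over $[q,p]$ and $s=s_c$. Let $\zeta_1,\dots,\zeta_r$ be the roots of
\begin{equation}\label{eqBinomial}
\sum_{k=0}^r(-1)^k\binom sk\zeta^{r-k}.
\end{equation}
This polynomial is monic and the absolute values of its other coefficients add up to at most $1$, so $|\zeta_l|\le1$. Also $\prod_l(1-\zeta_lT)\equiv(1-T)^s$ modulo $T^{r+1}$. Taking logarithms gives $\sum_l\zeta_l^k=s$ for $1\le k\le r$. The function
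\[
\psi(\zeta)=\int_q^{q+\zeta(p-q)}v=\sum_{k\ge1}\psi_k\zeta^k
\]
is bounded by $\Lambda$ for $|\zeta|\le2$, so $|\psi_k|\le\Lambda2^{-k}$. Consequently
\[
\Big|\sum_{l=1}^r\psi(\zeta_l)-s\,\psi(1)\Big|\le(r+1)\Lambda2^{-r}.
\]
Thus, with $r\le\Lambda$, the segments $[q,q+\zeta_l(p-q)]$ for all $c$ and $l$ represent $z$ with error at most $2^{-\beta_0-1}$. Move their ends to distinct nearby points of a sufficiently fine grid $2^{-\Lambda}\ZZ[i]$. The segments remain admissible, and the error becomes at most $2^{-\beta_0}$. These segments come first in our list. They satisfy~\eqref{eqBalanced} with $\beta=1$.

Finally, for $\nu=0,1,\dots$ apply~\eqref{eqCorrection} with $\beta=\beta_\nu=(3/2)^\nu\beta_0$ to the current error $w$, which is computed by Lemma~\ref{lemIntegrals}. Append those $c_{\nu l}$ for which $\delta_l\ne0$, and stop when $\beta_\nu\ge N$. This takes at most $J$ steps. The new segments are admissible and satisfy~\eqref{eqBalanced} with $\beta=\beta_\nu$. Property~(ii) follows from the choice of $\eta$ and of the grid.
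\end{proof}

\begin{proof}[Proof of Theorem~\ref{thFast}]
For the segments of Lemma~\ref{lemInversion}, the entries of $M$ are bounded by $2^\Lambda$, and so are the other factors in~\eqref{eqMain}. The integral of $\theta$ over $[0,1]^g$ is $1$, so $|\theta(w)|\ge1$ at some point $w$ of this cube. Apply Lemma~\ref{lemInversion} to $w-e$ with precision $L^{O(1)}$, chosen so that the Abel sum $z'$ satisfies $|\theta(e+z')|\ge\frac12$. Then~\eqref{eqMain} gives $|\Phi(z')|\le2^{L^{O(1)}}$, which is the lower bound for $|\theta(e)|$. The upper bound is in Lemma~\ref{lemBasic}. In particular $\Phi$ has Lipschitz constant $2^\Lambda$ on $|z|\le\Lambda$.

To evaluate $\Phi$ at such a point, apply Lemma~\ref{lemInversion} with precision $N\Lambda$ and compute the right side of~\eqref{eqMain}. Let $j<k$, let $P$ be an end of $c_j$, and put $\xi=x(P)$. Then
\[
\int_{c_k}K(P,\cdot)\,dx=\sum_lf_l(P)\int_{c_k}\frac{f_l^*\,dx}{\xi-x}.
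\]
If $|\xi-q_k|\ge3|p_k-q_k|$, Lemma~\ref{lemIntegrals} applies directly. Otherwise we subtract $f_l^*(\xi)$ in the numerators and apply the lemma. By~\eqref{eqDual}, the subtracted part contributes to the exponential of this integral the factor $(\xi-q_k)/(\xi-p_k)$ if $P$ lies in the disc of $c_k$, and the factor $1$ if it does not. The integrals of $K^0$ in $\EE_j$ are exactly the subtracted integrals with $\xi\in\{p_j,q_j\}$. So all exponents are computed fast. There are $\Lambda$ factors, each bounded by $2^\Lambda$, and $M$ has order at most $\Lambda$. Therefore $N\Lambda$ bits of working precision suffice, and the determinant of the rounded matrix is computed fast by exact arithmetic.

For the coordinate vectors $\varepsilon_j$ we have
\begin{equation}\label{eqCalibrate}
\Phi(\varepsilon_j)=(-1)^{m_j},\qquad\Phi(\tau\varepsilon_j)=\exp\big(\pi i(\tau m)_j-\pi i\tau_{jj}-2\pi ie_j\big).
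\end{equation}
These numbers have modulus at least $2^{-\Lambda}$, and they determine $m$ and $e$ modulo $\ZZ^g$. It remains to reduce $z$ modulo the periods, which needs $\tau$ to $N\Lambda$ bits, and to use $\theta(z)/\theta(e)=e^{-\pi im^T(z-e)}\Phi(z-e)$.
\end{proof}

\begin{remark}
The proof applies to any $z$ known to $N\Lambda$ bits. By finite differences with step $2^{-N\Lambda}$, one also obtains fast the partial derivatives of $\theta/\theta(e)$ of bounded order, and its derivatives of order at most $\Lambda$ along a line, at points with $|z|\le\Lambda$.
\end{remark}

\section{The constant factor}\label{secConst}

\begin{theorem}\label{thConstant}
There is a deterministic algorithm that, given a marked curve of size $L$, an integer $N\geq 2$, and $z\in\QQ(i)^g$ with coordinates of size at most $N$, computes $\tilde\theta(z,\tau)$ with error at most $2^{-N}$ in $(L+N)^{O(1)}$ bit operations.
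\end{theorem}

In this section $\Lambda$ means $(L+N)^{O(1)}$. Call $w$ a \emph{good point} of a marked curve if $|w|\le\Lambda$ and $|\theta(w)|\ge2^{-\Lambda}$. By Theorem~\ref{thFast}, the point $e$ is good, and the ratio of the values of $\theta$ at two good points is computable. So it suffices to compute $\theta$ at one good point. We say that two marked curves of size $\Lambda$ are \emph{linked} if the ratio of their theta functions, each taken at a good point, can be computed with relative error $2^{-\Lambda}$ in polynomial time. We shall join $X$ by $\Lambda$ links to a curve whose theta constant is close to $1$.

\subsection{Change of the marking and of the model}

\begin{lemma}\label{lemMarking}
Two marked curves of size $\Lambda$ with a given birational map of size $\Lambda$ between them are linked.
\end{lemma}
\begin{proof}
Pull back a basis of holomorphic differentials and compute its periods for both markings. This gives the integer symplectic matrix with $\tau'=(\fa\tau+\fb)(\fc\tau+\fd)^{-1}$. Its entries are at most $\Lambda$, because the inequality $|\int_c\omega|\le\|\omega\|$ holds on both models. The transformation formula~\cite[Ch.~V]{Igusa} reads
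\[
\theta\big((\fc\tau+\fd)^{-T}z,\tau'\big)=\zeta\det(\fc\tau+\fd)^{1/2}e^{\pi iz^T(\fc\tau+\fd)^{-1}\fc z}\,\theta[\epsilon](z,\tau),
\]
with an explicit half-integer characteristic $\epsilon$ and $\zeta^8=1$. The relation between $\im\tau'$ and $\im\tau$ shows that $(\fc\tau+\fd)^{-1}$ is bounded by $\Lambda$. So the formula relates good points to good points, and only $\zeta$ has to be found.

Suppose $\det\fc\neq0$. Then $\tau'=\fa\fc^{-1}-\Omega^{-1}$ with $\Omega=(\fc\tau+\fd)\fc^T$. Put $r=2|\det\fc|$. Poisson summation gives
\begin{gather*}
\theta(w,\tau')=\det(\Omega/i)^{1/2}\sum_{k\in\ZZ^g}\chi(k)\,e^{\pi i(w+k/r)^T\Omega(w+k/r)},\\
\chi(k)=r^{-g}\sum_{n\bmod r}e^{\pi in^T\fa\fc^{-1}n-2\pi ik^Tn/r}.
\end{gather*}
Substitute $w=(\fc\tau+\fd)^{-T}z$, remove the common Gaussian factor, and compare one Fourier coefficient in $z$ with the transformation formula. This expresses $\zeta$ through elementary factors and a single sum $\chi(k)$. A sum $\sum_{n\bmod r}e^{2\pi iT(n)/r}$ with an integer quadratic polynomial $T$ is computable in time polynomial in $g$, $\log r$ and the size of $T$~\cite[Theorem~1.1]{CCLL}.

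If $\det\fc=0$, choose an integer $0\le s\le g$ with $\det(s\fc-\fd)\neq0$. This determinant is not identically zero in $s$, as one sees from the Riemann matrix $-sI$ with $\im s<0$. Pass through the marking obtained by applying $\left(\begin{smallmatrix}0&-I\\I&sI\end{smallmatrix}\right)$. Both resulting transformations have an invertible lower left block.
\end{proof}

\begin{lemma}\label{lemNodal}
A projective plane model of $X$ whose only singularities are nodes can be computed, together with the birational map, in polynomial time.
\end{lemma}
\begin{proof}
A basis $\varphi_0,\dots,\varphi_n$ of $\LL((2g+2)R)$ embeds $X$ in $\PP^n$. The secant variety has dimension at most $3$ and degree at most $\Lambda$. A point of $\PP^n$ lies on at most $n$ of the hyperplanes $\sum_js^jX_j=0$. Cutting four times and using B\'ezout's theorem, we find that for some integers $0\le s_0,\dots,s_3\le\Lambda$ the corresponding hyperplanes have no common point on the secant variety. Then the four functions $\sum_js_k^j\varphi_j$ embed $X$ in $\PP^3$.

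A general projection from $\PP^3$ is birational onto a nodal curve~\cite[Theorem~IV.3.10]{Hartshorne}. The bad centres are defined by a first-order formula in a bounded number of variables with polynomials of degree at most $\Lambda$. So they lie on a surface of degree at most $\Lambda$, and some centre with integer coordinates at most $\Lambda$ is good. There are thus only $\Lambda$ candidates to try. For each one we find the equation of the image by linear algebra, and check that it has degree $2g+2$ and only nodes.
\end{proof}

\subsection{A pencil of plane curves}
By these lemmas and Lemma~\ref{lemBasic}(ii), we may assume that $F$ is nodal of total degree $d\geq3$. After a projective transformation with small integer entries and a scaling, $F$ is monic of degree $d$ in $y$, and its nodes are affine and have no vertical tangents. Let $T_d$ be the Chebyshev polynomial and put
\[
F_1=2^{1-d}\big(T_d(y-k_2)-T_{d-1}(x-k_1)\big).
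\]
This is an irreducible rational nodal curve with the same properties. Choose integers $0\le k_1,k_2\le\Lambda$ so that neither curve passes through a node of the other. Let $X_t$ be the projective curve $F_t=0$, where $F_t=(1-t)F+tF_1$. By Bertini's theorem $X_t$ is smooth for general $t$. Let $\Sigma$ consist of $0$, $1$ and the zeros of the discriminant of $F_t$, which is a polynomial in $t$ of size $\Lambda$.

\begin{lemma}\label{lemInterp}
Let $\psi$ be holomorphic with $|\psi|\le2^\Lambda$ in $|t-t_0|<8\varrho$, where $|\log\varrho|\le\Lambda$.
\begin{enumerate}[label=(\roman*)]
\item If $\psi$ can be evaluated in polynomial time at rational points within $2^{-\Lambda}$ of $t_0$, then so can $\psi$, $\psi'$ and $\int_{t_0}^t\psi$ for $|t-t_0|\le\varrho$.
\item If $|\psi|\ge2^{-\Lambda}$ somewhere in $|t-t_0|\le2\varrho$, then for every sufficiently large $n\le\Lambda$ we have $|\psi|\ge2^{-\Lambda}$ at more than $n$ out of $2n$ equally spaced points of $[t_0,t_0+\varrho]$.
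\end{enumerate}
\end{lemma}
\begin{proof}
Take $n$ nodes in the disc $|t-t_0|\le2\varrho$ at mutual distances at least $\epsilon\varrho$. By Hermite's formula, the interpolation polynomial differs from $\psi$ on this disc by at most $2(2/3)^n\sup|\psi|$. Changing the values at the nodes by $\delta$ changes it by at most $n(4/\epsilon)^n\delta$. This gives~(i). It also gives~(ii), since $n$ very small values would make $\psi$ too small on the whole disc.
\end{proof}

\begin{lemma}\label{lemStep}
Let $[t_0,t_1]$ be a segment of size $\Lambda$ that is admissible for $\Sigma$. Then $X_{t_0}$ and $X_{t_1}$, with any markings of size $\Lambda$, are linked.
\end{lemma}
\begin{proof}
Put $\varrho=|t_1-t_0|$ and continue the marking of $X_{t_0}$ over $|t-t_0|<32\varrho$. Then $\tau(t)$ and $v(t)$ are holomorphic in $t$. Apply the inequalities of Harnack and Borel--Carath\'eodory to the positive harmonic functions $\xi^TY(t)\xi$. They show that $\tau(t)$ and $Y(t)^{-1}$ are bounded by $\Lambda$ for $|t-t_0|\le8\varrho$. Write
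\[
v_j(t)=\varphi_j\,dx,\qquad\varphi_j=\Pi_j(x,y)/\partial_yF_t,\qquad\deg\Pi_j\le d-3.
\]
Lagrange's formula gives
\[
\Pi_j(x,\eta)=\sum_{y:\,F_t(x,y)=0}\varphi_j(x,y)\frac{F_t(x,\eta)}{\eta-y}.
\]
For $|x|,|\eta|\le1$ the quotients on the right are at most $2^\Lambda$. Integrating the square of the modulus over this bidisc and using $\|v_j\|^2=Y_{jj}$, we see that the coefficients of $\Pi_j$ are bounded by $2^\Lambda$.

For $|t-t_0|\le2^{-\Lambda}$, the polygons of the marking of $X_{t_0}$ avoid the critical values of $F_t$ and lift to the continued marking. So Section~\ref{secFast} applies to rational $t$ in this disc. By Lemma~\ref{lemInterp}(i) we can evaluate $\tau(t)$, $d\tau/dt$, and the coefficients of the $\Pi_j$ for $|t-t_0|\le\varrho$. The periods of $v(t_1)$ over the given marking of $X_{t_1}$ are at most $\Lambda$. They determine the integer matrix, with entries at most $\Lambda$, that relates it to the continued marking. By Lemma~\ref{lemMarking} we may assume that the two markings coincide.

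Let $w_0,w_1$ be good points for $\tau(t_0),\tau(t_1)$. Apply Lemma~\ref{lemInterp}(ii) to the two functions $s\mapsto\theta(w_0+s(w_1-w_0),\tau(t_k))$, $k=0,1$, with $[0,1]$ as the segment. It shows that one of $\Lambda$ explicit points is good for both matrices. We find such a point $w$ by Theorem~\ref{thFast}.

The function $\psi(t)=\theta(w,\tau(t))$ is bounded by $2^\Lambda$ for $|t-t_0|\le8\varrho$. Hence $|\psi|\ge2^{-\Lambda}$ in a disc of radius $2^{-\Lambda}$ around $t_0$. There the heat equation gives
\begin{equation}\label{eqHeat}
\frac{\psi'(t)}{\psi(t)}=\frac1{4\pi i}\sum_{j,k}\frac{d\tau_{jk}}{dt}\,\frac{\partial_j\partial_k\theta(w,\tau(t))}{\theta(w,\tau(t))}.
\end{equation}
The right side does not involve the constant factor, so it is computable by Theorem~\ref{thFast}. Lemma~\ref{lemInterp}(i) in the small disc gives $\psi(t)/\psi(t_0)$ near $t_0$. The same lemma in the large disc then gives $\psi(t_1)/\psi(t_0)$. Zeros of $\psi$ in the large disc do no harm.
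\end{proof}

\begin{lemma}\label{lemEnds}
For every sufficiently small $t_*=2^{-\Lambda}$ one can compute markings of $X_{t_*}$ and $X_{1-t_*}$ of size $\Lambda$ such that
\[
\big|\theta((e,0),\tau(t_*))/\theta(e,\tau)-1\big|\le2^{-N},\qquad\big|\theta(0,\tau(1-t_*))-1\big|\le2^{-N}.
\]
\end{lemma}
\begin{proof}
The second inequality is proved like the first, with $F_1$ in place of $F$, with $g=0$ and $\theta=1$. So we treat the first. Let $\Lambda_0$ denote quantities bounded by $L^{O(1)}$.

Around the $x$-coordinate of each node take a square of side $2^{-\Lambda_0}$ that meets neither the polygons of the marking nor other critical values. The two branches at the node give two discs in $X$ over this square. Choose $t_0=2^{-\Lambda_0}$ so small that $|t|<4t_0$ meets $\Sigma$ only at $0$, and that the marking of $X$ and the boundaries of these discs persist in $X_t$ for such $t$. For $t\neq0$, the two discs at the $j$th node merge into an annulus. By Rouch\'e's theorem it is a double cover of the square with two branch points. Let $a_{g+j}$ be one of its boundary components.

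Join the two boundary components by a lifted polygonal path outside all the annuli. Close the path through the $j$th annulus by going around one branch point. The resulting cycle $b'_j$ satisfies $a_{g+k}\cdot b'_j=\pm\delta_{jk}$. Change its sign if necessary and subtract multiples of $a_k,b_k$, $k\le g$, and then of the $a_{g+k}$. The coefficients are intersection numbers, hence at most $\Lambda$. We obtain cycles $b_{g+j}$ that complete a marking of $X_t$. For rational $t$ this marking is computed in time polynomial in $L$ and the size of $t$. The $b_{g+j}$ are unique up to multiples of the $a_{g+k}$. So $Y(t)$ is single-valued in the punctured disc and independent of the choices.

The total space of the pencil is smooth at the nodes of $F$. By the degeneration formula (\cite[Ch.~III]{Fay}; see~\cite{HN} for several nodes), the matrix
\[
\tau(t)-\frac{\log t}{2\pi i}\begin{pmatrix}0_g&0\\0&I\end{pmatrix}
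\]
is holomorphic at $t=0$, and its upper left $g\times g$ block there is $\tau$. Hence $\psi(s)=\theta((e,0),\tau(s^2))$ is holomorphic for $|s|^2\le t_0$, and $\psi(0)=\theta(e,\tau)$. Lemma~\ref{lemBasic}(iii) at $t=t_0$ and Harnack's inequality bound $Y(t)^{-1}$ by $\Lambda_0$ on the circle $|t|=t_0$. So $|\psi|\le2^{\Lambda_0}$ there. By Schwarz's lemma,
\[
|\psi(s)-\psi(0)|\le2^{\Lambda_0}|s|/\sqrt{t_0}.
\]
Since $|\psi(0)|\ge2^{-\Lambda_0}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thConstant}]
Apply Lemma~\ref{lemEnds} with precision $N+\Lambda$. Join $1-t_*$ to $t_*$ by two segments through a point $\frac12+ki$. Each point of $\Sigma$ lies on this path for at most two integers $k>0$, so some $k\le\Lambda$ avoids $\Sigma$. Cut the path into $\Lambda$ admissible segments of size $\Lambda$. At each intermediate vertex compute a new marking by Lemma~\ref{lemBasic}(ii). Thus the sizes do not grow along the path. Lemma~\ref{lemStep} links consecutive curves, and the relative errors add up. Starting from the value $1$ at $1-t_*$, we obtain $\theta(e,\tau)$ for the nodal model. Lemma~\ref{lemMarking} transfers it to the given marked curve, and Theorem~\ref{thFast} finishes the proof.
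\end{proof}

\section{Algorithms}\label{secAlgo}

\subsection{Algorithm to compute the theta function}
The preceding proofs give the following procedure. Its first two steps and its last step do not depend on $z$.

\begin{algo}\label{algTheta}\hfill
\begin{enumerate}
\item Compute $u_j,r_j,f_l,f_l^*,\kappa$ and $\Delta$ exactly. Compute $A,\tau,\rho_j,\mu$ by Lemma~\ref{lemIntegrals}.
\item Find $m$ and $e$ from~\eqref{eqCalibrate}, evaluating $\Phi$ as in the next two steps.
\item Reduce $z$ modulo the periods. Represent $z-e$ by segments, using first the roots of~\eqref{eqBinomial} and then the corrections~\eqref{eqCorrection}.
\item Compute $\Phi(z-e)$ by~\eqref{eqMain}. This gives $\tilde\theta(z)/\theta(e)$.
\item If the constant is needed, find $\theta(e)$ by integrating~\eqref{eqHeat} along the pencil.
\end{enumerate}
\end{algo}

\begin{remark}
We have not optimized the exponents or implemented the algorithm. For a general curve we prove only a polynomial bound in $N$ for the last step, not a quasi-linear one. The algorithm needs an equation of the curve, and we do not claim that the matrix $\tau$ alone suffices.
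\end{remark}

\subsection{Algorithm to compute Kleinian functions}
Let $f=4x^{2g+1}+\dots\in\KK[x]$ have no multiple roots, and let $L$ be the size of $\KK$ and $f$. Order the roots $e_1,\dots,e_{2g+1}$ by a generic real linear function of small size. Rectangles around $e_{2j-1},e_{2j}$ and around $e_{2j},\dots,e_{2g+1}$ give the standard marking of the curve $y^2=f(x)$, of size $L^{O(1)}$. For this marking the characteristic $\delta$ of the Riemann constants at infinity is explicitly known~\cite[Ch.~IIIa]{Mumford}. Let $A_f$ and $-\eta_f$ be the matrices of $a$-periods of the differentials $x^{j-1}dx/y$ and of the canonical differentials of the second kind~\cite[(1.3)]{BEL}. Then~\cite[\S2]{BEL}
\[
\sigma(u)=C\exp\big(\tfrac12u^T\eta_fA_f^{-1}u\big)\,\theta[\delta](A_f^{-1}u),\quad\zeta_j=\partial_j\log\sigma,\quad\wp_{jk}=-\partial_j\partial_k\log\sigma.
\]
The constant $C$ is fixed by the requirement that the lowest term of $\sigma$ at zero is $\det(u_{j+k-1})_{j,k\le n}$, where $n=\lfloor(g+1)/2\rfloor$, up to a conventional sign. We define $\tilde\theta[\delta]$ with the same Gaussian factor as $\tilde\theta$.

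\begin{corollary}\label{corKlein}
Let $u\in\QQ(i)^g$ have coordinates of size at most $N$, and put $z=A_f^{-1}u$. In $N(L+\log N)^{O(1)}$ bit operations one can compute, with error at most $2^{-N}$, numbers $\alpha,\beta$ such that
\[
\sigma(u)=e^\alpha\beta,\qquad\alpha=\tfrac12u^T\eta_fA_f^{-1}u+\pi(\im z)^TY^{-1}\im z,\qquad\beta=C\,\tilde\theta[\delta](z).
\]
The same bound holds for $\tilde\theta(z)$. It holds for $\zeta_j(u)$ and $\wp_{jk}(u)$ provided that $|\beta|\ge2^{-N}$.
\end{corollary}
\begin{proof}
After enlarging $\Delta$, Lemma~\ref{lemIntegrals} gives $A_f$ and $\eta_f$. The matrices $A_f^{\pm1}$ are bounded by $2^\Lambda$, since $A_f$ differs from $A$ by an exact invertible matrix of size $\Lambda$. Up to roots of unity and powers of $2$ and $\pi$ with exponents $O(g^2)$, both $C\theta(0)$ and $\theta(0)/\sqrt{\det A_f}$ are products of $O(g^2)$ factors $(e_j-e_k)^{\pm1/4}$. This follows from~\cite[\S2.1.1]{BEL} and from Thomae's formula~\cite[Ch.~IIIa, \S8]{Mumford}. So $\log|C|$ and $\log|\theta(0)|$ are bounded by $\Lambda$ in absolute value.

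On the $u_n$-axis $\sigma=\pm u_n^n+\dots$. Hence $\pm n!/(C\theta(e))$ is the $n$th derivative at zero of $\theta[\delta](A_f^{-1}u)/\theta(e)$ along this axis. It is computed fast by Theorem~\ref{thFast} and the remark after its proof. This gives $\beta$. The same theorem and remark, together with quasi-periodicity, give $\zeta_j$ and $\wp_{jk}$. Finally, Thomae's formula gives $\theta(0)^8$ fast, and Theorem~\ref{thConstant} with precision $L^{O(1)}$ selects the correct eighth root.
\end{proof}

\subsection{General Riemann matrices}
The hardness of Gaussian sums over lattices is well known. We include a short proof in our normalization, to show that the restriction to Jacobians cannot simply be dropped.

\begin{proposition}\label{propHard}
It is NP-hard to compute $\tilde\theta(z,\tau)/\theta(0,\tau)$ to $g^{O(1)}$ bits, even when $\tau=iY$, the entries of $Y$ are integers of modulus $O(g^3)$, and $z=\frac12\tau(1,\dots,1)^T$.
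\end{proposition}
\begin{proof}
Let $\Gamma$ be the adjacency matrix of a graph on $g$ vertices. Put $W=2g^2I+\Gamma$ and $Y=4gW$. Then $1\le\theta(0)\le2$, and $\tilde\theta(z)=\sum_se^{-\pi g\,s^TWs}$, where $s$ runs over the vectors with odd coordinates. Let $w$ be the minimum of $s^TWs$ over $s\in\{\pm1\}^g$. It equals $2g^3$, plus twice the number of edges, minus four times the size of a maximum cut. In particular $w\le2g^3$. For the other $s$ we have $|s|^2\ge g+8$ and $s^TWs\ge(2g^2-g)|s|^2$, so their total contribution is at most $2^ge^{-2\pi g^4}$. Hence
\[
\tfrac12e^{-\pi gw}\le\tilde\theta(z)/\theta(0)\le2^{g+1}e^{-\pi gw}.
\]
Since $e^{4\pi g}>2^{g+3}$, a precision of $O(g^4)$ bits determines $w$, and with it the maximum cut.
\end{proof}

\end{document}
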